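\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\lsa}{\lessapprox}
\newcommand{\wt}[1]{\langle #1\rangle_W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Power-like growth for defocusing NLS]{On the power-like growth of solutions to defocusing NLS on the Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation
$$i\partial_tu+\Delta u=u|u|^\alpha,\qquad (t,x)\in\R\times\R^d,$$
with $d\geq2$ and $0<\alpha<\frac4{d+2}$. By a theorem of Visciglia, all its finite energy solutions decay in $L^r$ for suitable $r>2$. We prove that, for every $s>1$, there are $\theta>0$ and a dense set of data in $H^s(\R^d)$ whose solutions satisfy $\|u(t)\|_{H^s}\geq|t|^\theta$ for all large $|t|$. The same growth occurs in some spaces $W^{s',r}$, $r>2$, in which all free waves with $H^s$ data tend to zero. The result covers every power $\alpha<\frac2d$ and, when $d\geq3$, an interval of short-range powers.
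\end{abstract}

\maketitle

\noindent We are interested in the large time behaviour of the solutions to
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=u|u|^\alpha,\quad (t,x)\in\R\times\R^d,\qquad u(0)=\varphi,
\end{equation}
where
\begin{equation}\label{alpha}
d\geq2\quad\hbox{and}\quad 0<\alpha<\frac4{d+2}.
\end{equation}
The problem is globally well-posed in $L^2$, $H^1$ and $H^2$, and conservation of mass and energy keeps $H^1$ solutions bounded in $H^1$ (see \cite{Caz}). Visciglia \cite{Vis} proved that, for every energy-subcritical $\alpha>0$ and every $\varphi\in H^1$,
\begin{equation}\label{decay}
\lim_{t\to\pm\infty}\|u(t)\|_{L^r}=0,\qquad 2<r<\frac{2d}{d-2}.
\end{equation}
When $\alpha>\frac4d$, this decay is the key to scattering \cite{GV,Nak}. For smaller powers one would like to know how much linear behaviour follows from \eqref{decay}, and whether the decay extends to the derivatives of smoother solutions. A closely related question, raised by Bourgain \cite{Bo} on the torus, is whether higher Sobolev norms can be unbounded, and how fast they can grow.

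Our result is that solutions obeying \eqref{decay} can send energy to high frequencies at a power-like rate, at all large times.

\begin{thm}\label{main}
Assume \eqref{alpha} and let $s>1$. There exist $\theta,\epsilon_0>0$, depending only on $d,\alpha,s$, with the following property. For every $\varphi_0\in H^s(\R^d)$ and every $\epsilon>0$ there is $\varphi$ with $\|\varphi-\varphi_0\|_{H^s}<\epsilon$ such that the solution to \eqref{NLS} satisfies
\begin{equation}\label{growth}
\|u(t)\|_{H^s}\geq|t|^\theta\quad\hbox{for all sufficiently large }|t|.
\end{equation}
More generally, for these $t$,
\begin{equation}\label{growthr}
\|u(t)\|_{W^{s',r}}\geq|t|^\theta\quad\hbox{whenever } s-\epsilon_0\leq s'\leq s,\ \ 2\leq r\leq2+\epsilon_0.
\end{equation}
Moreover $\limsup_{t\to\pm\infty}|t|^{-\theta}\|u(t)\|_{H^s}=\infty$ for all $\varphi$ in a dense $G_\delta$ subset of $H^s$.
\end{thm}

\begin{remark}
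For $1<s\leq2$ the norm in \eqref{growth} is finite at every time. Indeed, for bounded time and mass the flow is Lipschitz in $L^2$. Applying this to time translates bounds $\|\partial_tu(t)\|_{L^2}$. The equation and the Gagliardo--Nirenberg inequality then give $\|u(t)\|_{H^2}\leq C(1+\|\varphi\|_{H^2})$. Comparing $\varphi$ with its truncation to frequencies below $2^j$, and summing over $j$, one sees that $H^s$ is preserved. For larger $s$ the norm might be infinite, but the lower bounds are always carried by frequencies below $|t|^C$.
\end{remark}

\begin{remark}
If $\varphi\in H^s$, $r>2$ and $s'\leq s-d(\frac12-\frac1r)$, then $e^{it\Delta}\varphi\to0$ in $W^{s',r}$, by the dispersive estimate and density. By \eqref{growthr}, the analogue of \eqref{decay} in some of these spaces is false, even for small data.

Theorem \ref{main} also rules out, for generic data, scattering in $H^s$ and any modification of it by a unimodular Fourier multiplier. The known positive results concern localized data. For $\frac2d<\alpha<\frac4d$, solutions of finite energy and variance scatter in $L^2$ \cite{TY} and in $H^1$ \cite{BGTV}. For $\alpha<\frac2d$, modified wave operators are constructed in \cite{SW} for small nonvanishing analytic final data.
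\end{remark}

\begin{remark}
For the cubic equation on $\mathbb T^2$, arbitrarily large finite growth was obtained in \cite{CKSTT}, with time estimates in \cite{GK}, and infinite cascades are constructed in the recent preprint \cite{Chen}. Unbounded orbits on $\R\times\mathbb T^d$ were found in \cite{HPTV}. In these works the compact directions confine the solution. Without confinement, growth is known for instance for the Szeg\H o equation \cite{Poc}, which has no dispersion, and, at a logarithmic rate, for the logarithmic NLS \cite{CG}, whose energy has no sign. We know of no earlier power-like lower bound for \eqref{NLS}.
\end{remark}

\begin{remark}
We place small ripples on a wide plateau where $|u|$ is constant. The plateau lets the ripples interact through three-wave resonances. On a suitable tree of frequencies their amplitudes solve the dyadic model of turbulence studied in \cite{KP,FP} (see \cite{BBFM} for its version on a tree), in which energy moves monotonically upwards. The main difficulty is stability: Gronwall's lemma loses an exponential of the time, and we can afford only a power. This is dealt with in Section \ref{stab}.

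Several ideas come from earlier work. Generations of frequencies forming right angles appear in \cite{CKSTT}. The combination of a high order approximation with a bound on the linearized flow is the scheme of \cite{Gr}. The diagonalization near a constant state is that of Bogoliubov, in the form used in \cite{GNT}. The passage from instability to generic growth is as in \cite{Hani}.
\end{remark}

\begin{remark}
The exponent $\theta$ is small, and our data have no prescribed decay at infinity. We do not claim that \eqref{alpha} is sharp. The problem of scattering in $H^1$ itself is not addressed here.
\end{remark}

\noindent We now fix some notation. We set
$$F(u)=u|u|^\alpha,\qquad \sigma=\alpha/2,\qquad \gamma=\sigma(1+\sigma).$$
The $L^2$ norm is $\|\cdot\|$, $\langle f,g\rangle=\Re\int f\bar g$, and $W^{s',r}$ is the Bessel potential space. We write $x=(x_\parallel,x_\perp)\in\R^2\times\R^{d-2}$ and identify $\R^2\times\{0\}$ with $\C$. We fix a smooth radial function $0\leq\chi\leq1$, equal to $1$ for $|y|\leq\frac12$ and to $0$ for $|y|\geq1$. Constants $c,C>0$ depend only on $d,\alpha,s$.

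We shall use the Strichartz estimates in the following form (see \cite{Caz}). Let $(p,q)=(\frac{4(\alpha+2)}{d\alpha},\alpha+2)$ and $X(I)=L^\infty_IL^2_x\cap L^p_IL^q_x$, where $|I|\leq1$ and $t_0\in I$. If $i\partial_tf+\Delta f=Vf+G_1+G_2$, with $V(t,x)$ an $\R$-linear map of $\C$ of norm at most $C$, then
\begin{equation}\label{strich}
\|f\|_{X(I)}\leq C\big(\|f(t_0)\|+\|G_1\|_{L^1_IL^2_x}+\|G_2\|_{L^{p'}_IL^{q'}_x}\big).
\end{equation}
Since $\alpha<\frac4d$, we also have $\||f|^{1+\alpha}\|_{L^{p'}_IL^{q'}_x}\leq\|f\|_{X(I)}^{1+\alpha}$.

\section{A cascade on a tree}

Let $\nu=(3/4)^{s-1}<1$, fix an integer $n_0$ with $2^{6/n_0}\leq\nu^{-1}$, and put $l=3n_0$. Set $r_j=2$ if $n_0$ divides $j$ and $r_j=1$ otherwise, and let
$$\Lambda_j=r_1\cdots r_j=2^{\lfloor j/n_0\rfloor}.$$
For $N>l$ we consider
\begin{equation}\label{dyadic}
\dot\beta_j=r_j\beta_{j-1}^2-\beta_j\beta_{j+1},\quad 0\leq j\leq N,\qquad \beta_{-1}=\beta_{N+1}=0,
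\end{equation}
with $\beta_0(0)=1$ and $\beta_j(0)=0$ for $j\geq1$. The $\beta_j$ remain nonnegative. Define
$$E_j=\sum_{i\geq j}\frac{\beta_i^2}{\Lambda_i},\qquad M^2=\max_{0\leq j\leq N}\Lambda_jE_j.$$
Then $E_0\equiv1$ and $\dot E_{j+1}=2\beta_j^2\beta_{j+1}/\Lambda_j\geq0$. Hence the solution is global, $M$ is nondecreasing, $\beta_j\leq M$ and $1\leq M^2\leq\Lambda_N$.

\begin{lem}\label{ode}
There is $\tau_*\in[\Lambda_N^{-1/2},C]$ such that
$$\int_0^{\tau_*}M\,d\tau\leq CN,\qquad E_{N-l}(\tau)\geq\Lambda_N^{-1}\ \hbox{ for }\tau\geq\tau_*-\Lambda_N^{-1/2}.$$
\end{lem}

\begin{proof}
Suppose that the maximum defining $M_0=M(\tau_0)$ is attained at some $j\leq N-l$, and that $M\leq2M_0$ on $[\tau_0,\tau_1]$. We claim that $D=M_0(\tau_1-\tau_0)\leq C$.

Since $\Lambda_{j+l}=8\Lambda_j$, on this interval
\begin{equation}\label{low}
\sum_{i=j}^{j+l-1}\beta_i^2\geq\Lambda_j(E_j-E_{j+l})\geq\frac12M_0^2.
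\end{equation}
For these $i$, the formula for $\dot E_{i+1}$ gives $\int_{\tau_0}^{\tau_1}\beta_i^2\beta_{i+1}\leq2M_0^2$. By Cauchy--Schwarz, $\int_{\tau_0}^{\tau_1}\beta_i\beta_{i+1}\leq2M_0D^{1/2}$. Integrating
$$\frac d{d\tau}(\beta_i\beta_{i+1})\geq\beta_i^3-4M_0\beta_i\beta_{i+1}$$
we obtain $\int_{\tau_0}^{\tau_1}\beta_i^3\leq M_0^2(4+8D^{1/2})$. Together with \eqref{low} this gives $cD\leq1+D^{1/2}$, and the claim follows.

As long as $E_{N-l}<\Lambda_N^{-1}$, the maximum is attained at some $j<N-l$, because $M\geq1$. During this period the time spent with $2^n\leq M<2^{n+1}$ is therefore at most $C2^{-n}$, and only $n\leq N$ occurs. So the period ends at a time $\tau'\leq C$, and $\int_0^{\tau'}M\leq CN$. Take $\tau_*=\tau'+\Lambda_N^{-1/2}$.
\end{proof}

Next we introduce a tree $\T$. Its root has level $N$. Each vertex of level $j\geq1$ has $2r_j$ children of level $j-1$, grouped in $r_j$ pairs. Thus $|\T|\leq2\cdot4^N$. We denote by $j(v)$ the level of $v$, by $v^+$ its parent and by $v^*$ the other member of its pair.

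To each pair $(w,w^*)$ we attach a variable $\zeta$ with $|\zeta|=1$. We define $k_v\in\C$ by $k_{\rm root}=1$ and
$$k_w=\tfrac12(1+\zeta)k_{w^+},\qquad k_{w^*}=\tfrac12(1-\zeta)k_{w^+}.$$
The vectors $k_w,k_{w^*}$ are orthogonal, and their sum is $k_{w^+}$.

Let $\Gamma$ be the abelian group generated by the vertices, with the relations $w+w^*=w^+$. It is freely generated by the root and one member of each pair. The length $|m|$ of $m\in\Gamma$ is the least number of terms $\pm v$ with sum $m$. The maps $v\mapsto k_v$ and $v\mapsto|k_v|^2$ extend to additive maps $k(m)$ and $\varepsilon(m)$ on $\Gamma$. We put
$$Q(m)=|k(m)|^2-\varepsilon(m).$$

\begin{lem}\label{tree}
Distinct vertices are distinct in $\Gamma$, and three vertices satisfy $u+w=v$ only if $\{u,w\}$ is a pair with parent $v$. Moreover, given $J\geq2$, one can choose all the $\zeta$ with $\arg\zeta\in[\frac\pi3,\frac{2\pi}3]$ so that the following quantities have modulus at least $e^{-C_JN}$:
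\begin{enumerate}
\item $k(m)$, for $m\neq0$ and $|m|\leq J$;
\item $Q(m)$, for $m\notin\T\cup\{0\}$ and $|m|\leq J$;
\item $\det(k_u-k_w,k_v-k_w)$, for distinct $u,v,w\in\T$.
\end{enumerate}
\end{lem}

\begin{proof}
Order the pairs so that the pair containing a vertex precedes the pairs of its children. Given some vertices, consider the last pair which contains one of them, and let $\zeta$ be its variable. Only the members of this pair depend on $\zeta$, and they do so with opposite nonzero coefficients. This proves that distinct vertices are distinct in $\Gamma$. In a relation $u+w=v$ the terms in $\zeta$ must cancel. So either $\{u,w\}$ is this pair, and then $v$ is its parent, or $v\in\{u,w\}$, which is impossible.

We now show that none of the listed functions of the $\zeta$'s vanishes identically. For (1) and (2) we argue by induction on the number of pairs. If there is none, then $k(m)=m$ and $Q(m)=m^2-m$. Otherwise let $(w,w^*)$ be the last pair, with parent $v$ and variable $\zeta$. Write $m=m'+nw$, with $m'$ in the group of the smaller tree. The coefficient of $\zeta$ in $k(m)$ is $nk_v/2$, and (1) follows.

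The part of $Q(m)$ which depends on $\zeta$ is
$$n\Re\Big[\overline{\big(k(m')+\tfrac{n-1}2k_v\big)}\,k_v\zeta\Big].$$
If $Q(m)\equiv0$, then either $n=0$ and the inductive hypothesis applies, or $2m'=(1-n)v$ by (1). In the second case $m=aw+(1-a)w^*$ with $a=\frac{1+n}2$, and $Q(m)=(a^2-a)|k_v|^2$. Hence $m\in\{w,w^*\}$.

For (3), consider the last pair which meets $\{u,v,w\}$. If it contains just one of them, that point describes a circle while the other two, generically distinct, stay fixed. If it contains two, say $u$ and $v$, then $k_u,k_v$ describe the diameters of a circle centered at $k_{u^+}/2$. They can be always collinear with $k_w$ only if $2w=u^+$, which has been excluded.

Each function in the list, multiplied by $2i$ in case (3), is a Laurent polynomial $P$ in at most $(J+3)N$ variables. It has degrees between $-1$ and $1$ in each variable, and coefficients in $4^{-N}\Z$. Factoring a quadratic polynomial gives
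$$\int_{|\zeta|=1}|a_0+a_1\zeta+a_2\zeta^2|^{-1/4}|d\zeta|\leq C\big(\max_i|a_i|\big)^{-1/4}.$$
Choose the arguments independently and uniformly in $[\frac\pi3,\frac{2\pi}3]$. Applying this inequality in one variable after the other, we see that the expectation of $|P|^{-1/4}$ is at most $e^{C_JN}$. The list has at most $e^{C_JN}$ elements, so Markov's inequality concludes the proof.
\end{proof}

For such a choice, $|k_w|^2/|k_{w^+}|^2\in[\frac14,\frac34]$. Therefore $2^{-N}\leq|k_v|\leq1$ and $|k_w|^{2s}+|k_{w^*}|^{2s}\leq\nu|k_{w^+}|^{2s}$. The sums $S_j=\sum_{j(v)=j}|k_v|^{2s}$ then satisfy $\Lambda_jS_j\geq\nu^{-j}S_0$. Setting $S(\tau)=\sum_j\beta_j(\tau)^2S_j$, we get from Lemma \ref{ode}
\begin{equation}\label{gain}
S(\tau)\geq S(0)=S_0,\qquad S(\tau)\geq c\,\nu^{-N}\Lambda_N^{-1}S_0\ \hbox{ for }\tau\geq\tau_*-\Lambda_N^{-1/2}.
\end{equation}
Notice also that $|\log S_0|\leq CN$.

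\section{Approximate solutions}

We first choose the parameters. By \eqref{alpha}, the number $\varsigma=\frac4\alpha-d+2s$ is larger than $2s+2$. We fix integers $\kappa\geq4$ and $n$ such that
\begin{equation}\label{kappa}
\kappa(\varsigma-2s-2)\geq8d+2\varsigma,\qquad n\geq\max\{4/\alpha,\ \kappa s+1\}.
\end{equation}
We put $n_1=n+3\kappa+4d+4$ and apply Lemma \ref{tree} with $J=n_1^{n_1+1}$. For large $N$ and any real $K\geq e^N$ we set
$$h=K^{-A},\quad W=h^{-\kappa},\quad \ell=h^{-8},\quad \V=W^2\ell^d,\quad \tau=ht,\quad y=\Big(\frac{x_\parallel}{W\ell},\frac{x_\perp}\ell\Big).$$
Here $A$ is a large constant, which is chosen last.

\emph{We write $X\lsa Y$ if $|X|\leq K^CY$ with $C$ independent of $N$, $K$ and $A$.} For instance $|\T|\lsa1$ and $\exp(C\int_0^{\tau_*}M)\lsa1$. Only finitely many such constants occur. So, for $A$ large, each factor $K^C$ is absorbed by any fixed positive power of $h$. Throughout, $0\leq\tau\leq\tau_*$.

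The nonlinearity shifts the frequency of a ripple by $\sigma$, and we correct the right angles accordingly. Let $\xi_{\rm root}=W$ and, for a pair $(w,w^*)$ with parent $v$,
$$\xi_w,\ \xi_{w^*}=\tfrac12\xi_v\Big(1\pm\zeta\sqrt{1-\alpha|\xi_v|^{-2}}\Big),\qquad \omega_v=|\xi_v|^2+\sigma,$$
the last formula being used for all vertices. Then $2\xi_w\cdot\xi_{w^*}=\sigma$, so that $\xi_w+\xi_{w^*}=\xi_v$ and $\omega_w+\omega_{w^*}=\omega_v$. Thus we have additive maps $\xi(m),\omega(m)$ on $\Gamma$, and phases $\phi_m=\xi(m)\cdot x-\omega(m)t$. By induction $\xi_v-Wk_v\lsa W^{-1}$. Lemma \ref{tree} gives, for $|m|\leq J$ and distinct $u,v,w$,
\begin{equation}\label{nonres}
\begin{gathered}
W\lsa|\xi(m)|\ \ (m\neq0),\qquad W^2\lsa\big|\omega(m)-|\xi(m)|^2\big|\ \ (m\notin\T\cup\{0\}),\\
W^2\lsa|\det(\xi_u-\xi_w,\xi_v-\xi_w)|.
\end{gathered}
\end{equation}

Let $g(y)\geq0$ be smooth, equal to $0$ for $|y|\leq2$ and to $|y|$ for large $|y|$, and let $\mu=e^{-\alpha g}$. We look for an approximate solution of the form
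\begin{equation}\label{ansatz}
\begin{gathered}
u_a=e^{-g+i\Theta}Z,\qquad \Theta=-t\mu+h\vartheta,\\
Z=1+h\sum_{v\in\T}b_ve^{i\phi_v}+h^2\rho+h^3\sum_{m\notin\T\cup\{0\}}c_me^{i\phi_m}.
\end{gathered}
\end{equation}
The unknowns are functions of $(\tau,y)$, and $\rho,\vartheta$ are real. The leading amplitudes will be
$$b^0_v=i\gamma^{-1}\chi(y)\,\beta_{j(v)}\big(\chi(y)\tau\big),\qquad |b_v^0|\leq CM(\tau).$$

\begin{lem}\label{wkb}
There are smooth $b_v,\rho,\vartheta$ and $c_m$, $|m|\leq J$, and a real function $\rho^0$, which are $\lsa1$ together with their $(\tau,y)$-derivatives of any fixed order, and have the following properties. The functions $b_v,c_m,\rho^0$ are supported in $|y|\leq1$. Together with their derivatives,
\begin{equation}\label{lead}
b_v-b_v^0\lsa h,\qquad \rho-\rho^0\lsa h,\qquad \partial_\tau\vartheta+\alpha\rho^0+\gamma\sum_v|b_v^0|^2\lsa h.
\end{equation}
Finally,
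\begin{equation}\label{res}
\int_0^{\tau_*/h}\|(i\partial_t+\Delta)u_a-F(u_a)\|\,dt\leq h^{n+3}.
\end{equation}
\end{lem}

\begin{proof}
With $\Phi=-g+i\Theta$, the error equals $e^\Phi\mathcal R$, where
$$\mathcal R=(i\partial_t+\Delta)Z-h^2(\partial_\tau\vartheta)Z-\mu(F(Z)-Z)+2\nabla\Phi\cdot\nabla Z+(\Delta\Phi+\nabla\Phi\cdot\nabla\Phi)Z.$$
Here $\nabla$ is the gradient in $x$. Since $\xi(m)$ lies in the plane and has size $O(W)$, both $\nabla$ and $\xi(m)\cdot\nabla$ gain a factor $h^8$ on functions of $y$. They gain $h^7$ on $\Phi$.

We replace $F(Z)-Z$ by its Taylor polynomial of degree $n_1$ in $w=Z-1$, which begins with
$$\sigma(w+\bar w)+\gamma\big(\tfrac12w^2+|w|^2\big)+\tfrac12\sigma(\sigma-1)\bar w^2.$$
Then we set the coefficient of each $e^{i\phi_m}$ equal to zero, recalling that $\mu=1$ on the support of $b$ and $c$.

For $m=v\in\T$ the terms of order $h$ cancel, by the choice of $\omega_v$. By Lemma \ref{tree}, the terms of order $h^2$ are $i\partial_\tau b_v-\gamma q_v(b)$, where
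$$q_v(b)=\sum_{\{w,w^*\}:\,w^+=v}b_wb_{w^*}+b_{v^+}\overline{b_{v^*}}.$$
The sum is absent at level $0$, and the last term is absent at the root.

For $m=0$ the terms of order $h^2$ are real, and equal $-\partial_\tau\vartheta-\alpha\mu\rho-\gamma\sum|b_v|^2$. The imaginary part at order $h^3$ is $\partial_\tau\rho-q_0(b)$, with $q_0$ a real cubic form.

For the other $m$, the coefficient is $h^3(\omega(m)-|\xi(m)|^2)c_m$ plus terms of order $h$. The factor in front of $c_m$ has modulus at least $1$, by \eqref{nonres}, and we divide by it.

We arrive at the system
\begin{align*}
i\partial_\tau b_v-\gamma q_v(b)&=h\mathcal G_v,& \partial_\tau\rho-q_0(b)&=h\mathcal G',\\
\partial_\tau\vartheta+\alpha\mu\rho+\gamma\textstyle\sum|b_v|^2&=h\mathcal G'',& c_m&=h\mathcal G_m.
\end{align*}
The $\mathcal G$'s are polynomials in the unknowns, their conjugates and their derivatives of order at most two. Their coefficients are smooth functions of $(\tau,y)$ which are $\lsa1$ with all derivatives. Each monomial in $\mathcal G_v$ or $\mathcal G_m$ has a factor coming from $b$ or $c$.

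We keep the coefficients of the $\mathcal G$'s fixed, and expand the unknowns up to order $n_1$ in powers of the explicit factor $h$. At order zero we take $b=b^0$, which is a solution by \eqref{dyadic}, and $c=0$. We obtain $\rho=\rho^0$ and $\vartheta$ by integrating from $\tau=0$.

At each higher order, $c$ is given explicitly by the previous orders. The term in $b$ solves, for each $y$, the linearization of $i\partial_\tau b=\gamma q(b)$ at $b^0$, with a known source and zero data. Each $q_v$ has at most three monomials, so the propagator of this linear system has norm at most $\exp(C\int_0^{\tau_*}M)\lsa1$ on $\ell^\infty(\T)$. Then $\rho$ and $\vartheta$ follow by integration. By induction, and by differentiating the equations, all terms are $\lsa1$ with their derivatives, and $b,c$ are supported in $|y|\leq1$. The term of order $j$ in $c$ involves only $|m|\leq n_1^j$. Hence all harmonics which occur, including those in the error, have length at most $J$.

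The system is now satisfied up to $\lsa h^{n_1+1}$, and the Taylor remainder obeys the same bound. Undoing the divisions gives $\mathcal R\lsa W^2h^{n_1+1}$. Since $\|e^\Phi\|\leq C\V^{1/2}$, the left side of \eqref{res} is $\lsa W^2\V^{1/2}h^{n_1}=h^{n+4}$.
\end{proof}

To measure growth we use, for $R\geq1$ and a bounded open set $B$, the seminorm
$$[f]_{R,B}=\big\||D|^s\chi(D/R)f\big\|_{L^2(B)}.$$

\begin{lem}\label{norms}
Let $B=\{x:|y|<\frac12\}$. Then
$$\|u_a(0)\|^2\leq C\V,\quad \|u_a(0)\|_{\dot H^s}^2\leq Ch^2W^{2s}\V S_0,\quad [u_a(t)]_{8W,B}^2\geq ch^2W^{2s}\V S(\tau).$$
\end{lem}

\begin{proof}
The first bound is clear. The harmonic $m=0$ of $u_a$ has $H^s$ norm $\lsa\V^{1/2}\leq h^2W^s\V^{1/2}$. The other harmonics are supported where $e^\Phi=e^{-it+ih\vartheta}$. By \eqref{lead},
$$\Big\|u_a-he^{-it}\sum_vb_v^0e^{i\phi_v}\Big\|_{\dot H^s}\lsa h^2W^s\V^{1/2}.$$
Both $|D|^s$ and $|D|^s\chi(D/8W)$ act on $b_v^0e^{i\phi_v}$ as multiplication by $W^s|k_v|^s$, up to an error $\lsa W^{s-1}\V^{1/2}$ in $L^2$. We expand the square of the sum, inserting the weight $\chi(2y)$ for the lower bound. The terms with $u\neq v$ are integrals $\lsa\V/W$, by \eqref{nonres} and an integration by parts. The diagonal terms give the stated bounds, because $|b_v^0|=\gamma^{-1}\beta_{j(v)}$ on $B$. The errors are negligible, because $1\lsa S_0\leq S(\tau)$.
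\end{proof}

\section{Stability}\label{stab}

The following estimate is the main step of the proof.

\begin{lem}\label{linear}
Every solution to $i\partial_tf+\Delta f=F'(u_a)f$ satisfies
$$\|f(t)\|\leq h^{-2}\|f(t')\|,\qquad 0\leq t'\leq t\leq\tau_*/h.$$
\end{lem}

\begin{proof}
The coefficients are smooth with bounded derivatives, so by density we may assume that $f\in H^2$.

\medskip
\noindent\emph{First step: the equation.}
Write $f=e^{i\Theta}z$, $z=z_1+iz_2$, and let $a=\sqrt\mu$. Then
\begin{equation}\label{zeq}
\partial_tz=i\Delta z-i\alpha a^2z_1+\mathcal Dz-i(V_1z+V_2\bar z),
\end{equation}
where $\mathcal D=-2\nabla\Theta\cdot\nabla-(\Delta\Theta)$ is real and skew-adjoint, and
$$V_1=(1+\sigma)\mu(|Z|^\alpha-1)+h^2\partial_\tau\vartheta+|\nabla\Theta|^2,\qquad V_2=\sigma\mu(|Z|^{\alpha-2}Z^2-1).$$
From now on let $w=h\sum_vb_ve^{i\phi_v}$. Taylor's formula gives, up to errors $\lsa h^3$ in $L^\infty$,
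\begin{equation}\label{pot}
V_1=\gamma(w+\bar w)+V_0+V_1'',\qquad V_2=\gamma(w+\bar w)-2\sigma\bar w+V_0+V_2''.
\end{equation}
Here $V_1'',V_2''$ are sums of terms $h^2\beta(\tau,y)e^{i\phi_m}$, with $0<|m|\leq2$ and with $\beta\lsa1$ smooth and supported in $|y|\leq1$. The nonoscillating term is
$$V_0=h^2\Big(2\sigma^2\rho^0+\sigma(\sigma^2-1)\sum_v|b_v^0|^2\Big).$$
It is important that the same $V_0$ appears in both potentials. Indeed, with $\Sigma=\sum|b_v^0|^2$, the nonoscillating part of $h^{-2}V_1$ is $2\gamma\rho^0+\gamma\sigma\Sigma+\partial_\tau\vartheta$ to leading order, and we use \eqref{lead}.

\medskip
\noindent\emph{Second step: the norm.}
Introduce the Fourier multipliers
$$\mathcal H=h^2-\Delta,\qquad \Omega=\sqrt{\mathcal H(\mathcal H+\alpha)},\qquad U=\sqrt{\mathcal H/(\mathcal H+\alpha)}.$$
They satisfy $ch\leq U\leq1$, $\Omega\geq ch$, $\mathcal H\Omega^{-1}=U$ and $U+\alpha\Omega^{-1}=U^{-1}$. Define
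$$\N=\langle Uz,z\rangle+\alpha\langle\Omega^{-1}az_1,az_1\rangle,\qquad ch\|z\|^2\leq\N\leq Ch^{-1}\|z\|^2.$$
The symbols of $U$, $U^{1/2}$, $\Omega^{-1}$, $\Omega^{-1/2}$ have Lipschitz constants at most $Ch^{-2}$. Their commutators with a fixed Schwartz function of $y$ therefore have norm at most $Ch^{-2}/\ell=Ch^6$ on $L^2$. Also $\|[\Delta,a]\Omega^{-1}\|_{L^2\to L^2}\leq Ch^7$.

We compute the contribution of each term in \eqref{zeq} to $\frac12\dot\N$. The first two terms give
$$\alpha\big\langle(-\Delta\circ a\Omega^{-1}a-Ua^2)z_1,z_2\big\rangle=-\alpha h^2\langle\Omega^{-1}az_1,az_2\rangle+O(h^6\|z\|^2).$$
This is $O(h\N)$, because $\Omega^{-1}\leq h^{-2}U$. The term $\mathcal Dz$ gives
$$-\langle\mathcal D(U-1)z,z\rangle-\alpha\langle\mathcal D(a\Omega^{-1}az_1),z_1\rangle\lsa h^6\|z\|^2.$$
The errors in \eqref{pot} give $\lsa h^2\N$. From here on $V_1,V_2$ denote the right sides of \eqref{pot}, which are supported in $|y|\leq1$, and $G=V_1z+V_2\bar z$.

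Let $\tilde z=\chi(y/2)z$. Notice that $a=1$ on its support, and that $\tilde z=z$ on the support of $G$. Set
$$\psi=U^{-1/2}\tilde z_1+iU^{1/2}\tilde z_2,\qquad \tilde z=U_+\psi+U_-\bar\psi,\qquad U_\pm=\tfrac12(U^{1/2}\pm U^{-1/2}).$$
The commutator bounds give $\|\psi\|^2\leq C\N$. They also show that $-iG$ contributes to $\frac12\dot\N$, up to $O(h^6\|z\|^2)$, the amount
$$\langle U^{-1}\tilde z_1,\Im G\rangle-\langle U\tilde z_2,\Re G\rangle.$$
This is one half of the derivative of the quadratic form $\int V_1|\tilde z|^2+\Re(V_2\bar{\tilde z}^2)$ along the rotation $\psi\mapsto e^{i\epsilon}\psi$. The terms of type $\psi\bar\psi$ are invariant under this rotation. Hence
\begin{equation}\label{Ndot}
\dot\N=4\Im H+O(h\N),\quad H=\int V_1\,U_+\bar\psi\,U_-\bar\psi+\tfrac12V_2(U_+\bar\psi)^2+\tfrac12\overline{V_2}(U_-\bar\psi)^2.
\end{equation}

\medskip
\noindent\emph{Third step: reduction to the terms of first order.}
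The contribution of $V_0$ to $H$ is $\frac12\int V_0(U^{1/2}\bar\psi)^2\lsa h^2\N$.

In the oscillating terms of \eqref{pot}, including $w$, we replace every coefficient $\beta(\tau,y)$ by $\beta^\flat=\chi(h^2D_y)\beta$. This changes the potentials by $\lsa h^3$, and hence $H$ by $\lsa h^2\N$. We have $\|b_v^\flat\|_{L^\infty}\leq CM(\tau)$. Each oscillating term of $H$ is now a power of $h$ times
\begin{equation}\label{bil}
e^{-i\omega(m)t}\iint\widehat{\beta^\flat}\big(\xi+\eta-\xi(m)\big)\,\mathfrak a(\xi,\eta)\,\overline{\hat\psi(\xi)}\,\overline{\hat\psi(\eta)}\,d\xi\,d\eta,
\end{equation}
where the Fourier transform is taken in $x$. The function $\widehat{\beta^\flat}$ and its $\tau$-derivative have $L^1$ norm $\lsa1$, and are supported in
\begin{equation}\label{box}
\{\xi:\ |\xi_\parallel|\leq h^6/W,\ |\xi_\perp|\leq h^6\}.
\end{equation}
By Schur's test, \eqref{bil} is $\lsa\sup|\mathfrak a|\,\|\psi\|^2$, the supremum being taken over the support of the integrand.

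By \eqref{nonres}, one of $|\xi|,|\eta|$ exceeds $W^{1/2}\geq h^{-2}$ on this support. Consequently
\begin{equation}\label{onehigh}
|U_\pm(\xi)U_\pm(\eta)|\leq Ch^{-1/2}\ \hbox{ for all signs},\qquad |U_-(\xi)U_-(\eta)|\leq Ch^3.
\end{equation}
So $V_1'',V_2''$ contribute $\lsa h^{3/2}\N$. The remaining part of $H$ is
$$\frac\gamma2\int(w^\flat+\overline{w^\flat})(U^{1/2}\bar\psi)^2-\sigma\int\overline{w^\flat}\,(U_+\bar\psi)^2-\sigma\int w^\flat(U_-\bar\psi)^2,$$
and the last integral is $\lsa h^4\N$ by \eqref{onehigh}.

\medskip
\noindent\emph{Fourth step: the resonant terms.}
Let $\wt\xi=1+|\xi_\parallel|/W+|\xi_\perp|$ and
$$\mathcal A_v=\big\{\xi:\ |\Omega(\xi)+\Omega(\xi_v-\xi)-\omega_v|\leq h^{1/4}\wt\xi\big\}.$$
We claim that
\begin{equation}\label{mult}
U(\xi)\cdot\#\{v:\xi\in\mathcal A_v\}\leq3\qquad\forall\,\xi\in\R^d.
\end{equation}
By \eqref{nonres}, at most one $v$ has $|\xi_v-\xi|<W^{1/2}$. For the others, $\Omega(\xi_v-\xi)=|\xi_v-\xi|^2+\sigma+O(h^2)$, so $\xi\in\mathcal A_v$ implies
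\begin{equation}\label{affine}
\big|\Omega(\xi)+|\xi|^2-2\xi_\parallel\cdot\xi_v\big|\leq2h^{1/4}\wt\xi.
\end{equation}
If \eqref{affine} holds for at most two vertices, then \eqref{mult} follows from $U\leq1$. Suppose that it holds for three. Subtracting, and using the determinant bound in \eqref{nonres}, we get $W|\xi_\parallel|\lsa h^{1/4}\wt\xi$. Going back to \eqref{affine}, we get $\Omega(\xi)\lsa h^{1/4}\wt\xi$. Since $\wt\xi\leq1+C\Omega(\xi)$, this gives $U(\xi)\leq\Omega(\xi)/\alpha\lsa h^{1/4}$. As $|\T|\lsa1$, \eqref{mult} holds in this case too.

Let $\Pi_v$ be the Fourier projection on $\mathcal A_v$. In $\int w^\flat(U^{1/2}\bar\psi)^2$ we call resonant the part of the $v$-th term where both $\xi$ and $\eta$ belong to $\mathcal A_v$. By \eqref{mult}, the sum of these parts is at most
\begin{equation}\label{resonant}
h\sum_v\|b_v^\flat\|_{L^\infty}\|U^{1/2}\Pi_v\psi\|^2\leq ChM(\tau)\,\N.
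\end{equation}
No factor $K^C$ is lost in this estimate.

\medskip
\noindent\emph{Fifth step: the nonresonant terms.}
What is left of $H$ is a sum $H'$ of terms \eqref{bil} with $m=\pm v$, each multiplied by $h$. On their supports $\wt\xi$ and $\wt\eta$ are comparable. Put $\delta_m=\Omega(\xi)+\Omega(\eta)-\omega(m)$. We claim that, on these supports,
\begin{equation}\label{div}
|\mathfrak a/\delta_m|\leq Ch^{-1/4}\wt\xi^{-1}.
\end{equation}
For $m=-v$ we have $\delta_m\geq W+|\xi|^2$, and we use \eqref{onehigh}. For $m=v$ we have $|\mathfrak a|\leq C$, and by symmetry we may assume that $\xi\notin\mathcal A_v$. Now $|\nabla_\parallel\Omega|\leq C(1+|\xi_\parallel|)$ and $|\nabla_\perp\Omega|\leq C(1+|\xi_\perp|)$, so \eqref{box} gives $|\Omega(\eta)-\Omega(\xi_v-\xi)|\leq Ch^6\wt\xi$. Hence $|\delta_m|\geq\frac12h^{1/4}\wt\xi$, and \eqref{div} follows.

Next we show that
\begin{equation}\label{psieq}
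\partial_t\psi=-i\Omega\psi+\mathcal E,\qquad \|\wt D^{-1}\mathcal E\|\lsa h^{1/2}\N^{1/2}.
\end{equation}
Multiply \eqref{zeq} by $\chi(y/2)$. The terms $-i\mathcal H\tilde z-i\alpha\tilde z_1$ become exactly $-i\Omega\psi$. A multiplication operator of size $\epsilon$ acting on $\tilde z$ becomes an operator of norm at most $C\epsilon/h$ acting on $\psi$. This bounds by $\lsa h\N^{1/2}$ the difference between $\mathcal H$ and $-\Delta$, and all the potentials except those linear in $w^\flat$. The latter contribute $\lsa h^{1/2}\N^{1/2}$, because they couple two frequencies one of which exceeds $W^{1/2}$, as in \eqref{onehigh}. There remain $[\Delta,\chi(y/2)]z$ and $\chi(y/2)\mathcal Dz$. In these operators the coefficients of $\nabla_\parallel$ are $\lsa h^7/W$, and the other coefficients are $\lsa h^7$. Writing them in divergence form, we see that they contribute $\lsa h^6\N^{1/2}$ to $\|\wt D^{-1}\mathcal E\|$. This proves \eqref{psieq}.

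Let $\mathcal C$ be obtained from $H'$ by replacing each symbol $\mathfrak a$ with $\mathfrak a/(i\delta_m)$. By \eqref{div}, \eqref{psieq} and $\partial_t\beta^\flat=h\partial_\tau\beta^\flat$,
$$\mathcal C\lsa h^{3/4}\N,\qquad \dot{\mathcal C}-H'\lsa h^{5/4}\N.$$
Therefore $\N'=\N-4\Im\mathcal C$ lies between $\frac12\N$ and $2\N$. By \eqref{Ndot} and \eqref{resonant},
$$\dot\N'\leq ChM(ht)\,\N'.$$
Lemma \ref{ode} now gives $\N(t)\leq e^{CN}\N(t')$. Hence $\|z(t)\|\lsa h^{-1}\|z(t')\|$, and the proof is complete.
\end{proof}

\begin{lem}\label{nonlinear}
The solution $u$ to \eqref{NLS} with $u(0)=u_a(0)$ satisfies $\|u(t)-u_a(t)\|\leq h^n$ for $0\leq t\leq\tau_*/h$.
\end{lem}

\begin{proof}
Since $\alpha<1$, the derivative $F'$ is H\"older continuous of order $\alpha$. So $f=u-u_a$ solves the linearized equation with two sources: the error in \eqref{res}, and a term bounded by $C|f|^{1+\alpha}$.

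Let $Y(t)$ be the supremum of $\|f\|_{X(I)}$ over the intervals $I\subset[0,t]$ with $|I|\leq1$. Split $[0,t]$ into at most $C/h$ such intervals. We estimate the effect of the sources on each interval by \eqref{strich}, and propagate it to later times by Lemma \ref{linear}. Using \eqref{strich} once more, we get
$$Y(t)\leq Ch^{-2}\big(h^{n+3}+h^{-1}Y(t)^{1+\alpha}\big).$$
The function $Y$ is continuous, $Y(0)=0$ and $n\alpha\geq4$. Hence $Y\leq h^n$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first rescale the solutions just constructed. This is where \eqref{alpha} is needed: the plateau has only two sides of length comparable to a multiple of $W$.

\begin{prop}\label{bump}
There is $C_1$ such that the following holds for $N$ large and $T\geq e^{C_1N}$. There exist a Schwartz function $\varphi$, a number $1\leq R\leq T^C$ and a bounded open set $B$ with $|B|\leq T^C$, such that
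$$\|\varphi\|_{H^s}\leq C\Lambda_N^{-1}$$
and the solution to \eqref{NLS} satisfies
$$[u(t)]_{R,B}\geq c\,\nu^{-N/4}\qquad\hbox{for }(1-c\Lambda_N^{-1/2})T\leq t\leq T.$$
\end{prop}

\begin{proof}
Let $u$ be given by Lemma \ref{nonlinear}. By \eqref{kappa}, $[u-u_a]_{8W,B}\leq(8W)^sh^n\leq1$. Hence $u$ satisfies the bounds of Lemma \ref{norms}. Consider the solution
$$u_\lambda(t,x)=\lambda^{-2/\alpha}u(t/\lambda^2,x/\lambda),\qquad \lambda^\varsigma=h^2W^{2s}\V S_0\Lambda_N^2\geq1.$$
The square of the $\dot H^s$ norm is multiplied by $\lambda^{-\varsigma}$, and the mass by $\lambda^{2s-\varsigma}$. Thus
$$\|u_\lambda(0)\|_{\dot H^s}\leq C\Lambda_N^{-1},\qquad \|u_\lambda(0)\|^2\leq C\Lambda_N^{-2}\frac{(\lambda/W)^{2s}}{h^2S_0}.$$
By \eqref{kappa}, $(\lambda/W)^\varsigma\lsa W^{2s+2-\varsigma}h^{-8d}\leq h^{2\varsigma}$. So $\lambda/W\lsa h^2$, and the mass is at most $\Lambda_N^{-2}$.

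Let $R=8W/\lambda$ and $T=\lambda^2\tau_*/h$. By \eqref{gain}, $\tau_*\leq C$ and the choice of $n_0$,
$$[u_\lambda(t)]_{R,\lambda B}\geq c\,\nu^{-N/2}\Lambda_N^{-3/2}\geq c\,\nu^{-N/4}$$
on the stated time interval.

Finally, $T=K^{A'}T_N$, where $A'\geq1$ is a constant and $T_N$ is independent of $K$, with $|\log T_N|\leq CN$. If $C_1$ is large, every $T\geq e^{C_1N}$ is therefore obtained for some $K$ with $e^N\leq K\leq T^2$. The bounds on $R$ and $|\lambda B|$ follow.
\end{proof}

We shall superpose these solutions by means of the following variant of Lemma 1.1 in \cite{Vis}.

\begin{lem}\label{weak}
Let $\varphi_j\rightharpoonup\varphi$ in $H^1$, and let $u_j,u$ be the corresponding solutions. For all $R$ and $B$, $[u_j(t)-u(t)]_{R,B}\to0$ uniformly on bounded time intervals.
\end{lem}

\begin{proof}
The $u_j$ are bounded in $L^\infty_tH^1_x$, and the $\partial_tu_j$ in $L^\infty_tH^{-1}_x$. By the theorems of Rellich and Ascoli, every subsequence has a further subsequence which converges in $C([-T,T];L^2_{loc})$. The limit is a solution in $L^\infty_tH^1_x$ with datum $\varphi$, so it equals $u$ by uniqueness in this class \cite{Caz}. Hence $u_j(t)\rightharpoonup u(t)$ in $L^2$, uniformly for $|t|\leq T$. The operator $1_B|D|^s\chi(D/R)$ is Hilbert--Schmidt, hence compact, and the conclusion follows.
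\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $3\theta=|\log\nu|/(4C_1)$, and fix a large $N_0$. For each $N\geq N_0$ we cover $[e^{C_1N},e^{C_1(N+1)}]$ by at most $C\Lambda_N^{1/2}$ of the time intervals in Proposition \ref{bump}, with $T$ in this same range. For negative times we use the complex conjugates of the corresponding data.

We obtain a sequence of data $\phi^j$, with solutions $u^j$, compact intervals $I_j$, and pairs $(R_j,B_j)$, $j\geq1$. The $I_j$ cover all large $|t|$, and for $t\in I_j$
$$[u^j(t)]_{R_j,B_j}>c|t|^{3\theta},\qquad R_j,\ |B_j|\leq|t|^C.$$
If $N_0$ is large, we also have
$$\sum_j\|\phi^j\|_{H^s}\leq C\sum_{N\geq N_0}\Lambda_N^{-1/2}<\epsilon.$$

We define inductively $\varphi_j=\varphi_{j-1}+\phi^j(\cdot-x_j)$, in such a way that the solution $u_j$ with datum $\varphi_j$ satisfies
\begin{equation}\label{ind}
[u_j(t)]_{R_i,B_i+x_i}>c|t|^{3\theta}\qquad\forall\,t\in I_i,\quad 1\leq i\leq j.
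\end{equation}
This is possible. Indeed, as $|x_j|\to\infty$, we have $\varphi_j\rightharpoonup\varphi_{j-1}$ and $\varphi_j(\cdot+x_j)\rightharpoonup\phi^j$ in $H^1$. By Lemma \ref{weak}, the first convergence gives \eqref{ind} for $i<j$, and the second gives it for $i=j$, once $|x_j|$ is large.

The $\varphi_j$ converge in $H^s$ to some $\varphi$ with $\|\varphi-\varphi_0\|_{H^s}<\epsilon$. By Lemma \ref{weak}, the corresponding solution satisfies $[u(t)]_{R_i,B_i+x_i}\geq c|t|^{3\theta}$ for all $i$ and all $t\in I_i$.

By H\"older's inequality and Mikhlin's theorem, for $0\leq s'\leq s$ and $2\leq r\leq3$,
$$[f]_{R,B}\leq C|B|^{\frac12-\frac1r}R^{s-s'}\|f\|_{W^{s',r}}.$$
If $\epsilon_0$ is small, we deduce that $\|u(t)\|_{W^{s',r}}\geq c|t|^{2\theta}$ for large $|t|$, in the range of \eqref{growthr}. This proves \eqref{growth} and \eqref{growthr}.

For the last statement, consider the sets
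$$\mathcal O_j^\pm=\big\{\varphi\in H^s:\ \|u(\pm t)\|_{H^s}>jt^\theta\hbox{ for some }t>j\big\}.$$
They are open, since the flow is continuous in $L^2$ and the $H^s$ norm is lower semicontinuous on $L^2$. They are dense by the bound just proved. By Baire's theorem their intersection is a dense $G_\delta$.
\end{proof}

\end{document}
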